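\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\z}{\zeta}
\newcommand{\zb}{\bar\zeta}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\diam}{diam}

\title{The Brou\'e--Malle--Rouquier freeness theorem\\
for the infinite quotients of the braid groups}
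\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} Let $H_n(k)$ be the quotient of the group algebra of the braid group $B_n$ by a generic polynomial relation of degree $k$ on the generators. For $1/n+1/k>1/2$ it is the Hecke algebra of a finite complex reflection group, and it is free by the Brou\'e--Malle--Rouquier freeness theorem. We prove that $H_n(k)$ is free over $\ZZ[u_1^{\pm1},\dots,u_k^{\pm1}]$ for all $n$ and $k$, with a basis of braids indexed by Coxeter's quotient $B_n/(s_i^k)$. In particular, the cubic Hecke algebra on any number of strands is free. The same holds in type $B$, and for the mixed braid groups attached to any system of weights satisfying Mostow's integrality condition. The basis consists of geodesics for a negatively curved orbifold metric, which we obtain from hyperbolic cone surfaces.

\medskip
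\noindent\textbf{Keywords:} Hecke algebras, BMR freeness theorem, braid groups, Shephard groups, Weil--Petersson metric.

\section*{Introduction}

The braid group $B_n$, with standard generators $s_1,\dots,s_{n-1}$, has the symmetric group as its quotient by the relations $s_i^2=1$. Coxeter \cite{Cox} studied the quotients $G_n(k)$ by the relations $s_i^k=1$, and showed that they are finite exactly when $1/n+1/k>1/2$. For $n,k\geq3$ this leaves five groups, the complex reflection groups $G_4$, $G_8$, $G_{16}$, $G_{25}$ and $G_{32}$.

Each of the groups $G_n(k)$, finite or not, has a generic Hecke algebra
\[
H_n(k)=RB_n\big/\big((s_i-u_1)\cdots(s_i-u_k)\big),\qquad R=\ZZ[u_1^{\pm1},\dots,u_k^{\pm1}].
\]
Every finite dimensional representation of $B_n$ over an algebraically closed field factors through one of these algebras. The cubic algebras $H_n(3)$ also carry every invariant of oriented links with a cubic skein relation on braids, such as the Kauffman and Links--Gould polynomials.

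Brou\'e, Malle and Rouquier \cite{BMR} conjectured that the Hecke algebra of a finite complex reflection group $W$ is free of rank $|W|$. Among Coxeter's quotients, the cubic cases are treated by Marin \cite{Mar}, and $H_3(4)$ and $H_3(5)$ by Chavli \cite{Cha}, together with the tetrahedral and octahedral families. The remaining cases of the conjecture were settled in \cite{MP,Mar2,Tsu}, and the proof of the companion trace conjecture was recently completed in \cite{CCPP}. These results stop at Coxeter's bound. For instance, they reach the cubic Hecke algebra only up to five strands, whereas links require all $n$. Our goal is to remove the bound.

\begin{mainthm}
For all $n,k\geq2$, the algebra $H_n(k)$ is a free $R$-module. It has a basis consisting of one braid above each element of $G_n(k)$. The natural maps $G_n(k)\to G_{n+1}(k)$ and $H_n(k)\to H_{n+1}(k)$ are injective.
\end{mainthm}

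The closest earlier work on infinite groups is the following. Etingof and Rains \cite{ER} deformed the even subgroups of Coxeter groups. These include the triangle groups, of which the $G_3(k)$ are central extensions. Etingof \cite{Eti} proved that the Hecke algebra of a complex orbifold is flat over formal power series if the universal cover is a manifold with no rational $\pi_2$. The $G_n(k)$ are Shephard groups. Several classes of such groups are studied in \cite{Gol,Gol2,HH,Hua}, and the groups $G_4(k)$ in \cite{Dlu}. To our knowledge, the freeness of $H_n(k)$ was open for the infinite groups $G_n(k)$ with $n\geq4$.

In Section 1 we state a more general theorem, for braids whose strands carry weights. We realise the quotient group as the fundamental group of an orbifold, using the theory of Deligne and Mostow. For $G_n(k)$ each point has weight $1/2-1/k$. Their theory provides a complex hyperbolic structure only while the total weight is less than $2$, so it covers only finitely many $n$ for a given $k\geq3$.

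In Section 2 we replace this structure by the Weil--Petersson metric of hyperbolic spheres with cone points of the same weights, which exists for all large $n$. This metric was introduced by Takhtajan and Zograf \cite{TZ}. Schumacher and Trapani \cite{ST} computed its curvature for weights greater than $1/2$. We need smaller weights, for which cone points can collide, as in Hassett's spaces \cite{Has,AMN}. We show that the curvature is still negative, that the metric extends across the collisions to a $C^1$ orbifold metric, and that it is nearly a product at the remaining degenerations. The last estimate is modelled on Masur's \cite{Mas}.

The metric is incomplete. In Section 3 we prove that, after smoothing, any two points of the universal cover are nevertheless joined by a unique geodesic. For Teichm\"uller space this is a theorem of Wolpert \cite{Wol2}. His proof uses length functions of curves. These do not descend to our cover, and we give a different argument.

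In Section 4 we prove that the geodesics span the Hecke algebra. Their independence then follows from Etingof's theorem. The treatment of the boundary follows the idea of non-refraction of Weil--Petersson geodesics \cite{DW,Wol3}. Related Morse and Floer theoretic descriptions of Hecke algebras appear in \cite{Gri,HKTY}. Section 5 proves the injectivity statement.

Our method needs configurations of points, so it does not treat the infinite Shephard groups of types $E$, $F$ and $H$.

\section{The quotients of the braid groups}

In this section we define our algebras and the orbifolds attached to them.

\subsection{Generic Hecke algebras}

Fix $n\geq3$, a partition of $\{1,\dots,n\}$ into \emph{colours}, and \emph{weights} $a_i\in(0,1]$ depending only on the colour of $i$. For a subset $S$, put $a_S=\sum_{i\in S}a_i$. Let $\Sigma_S$ be the group of colour preserving permutations of $S$, let $V_S$ be $\CC^S$ modulo translations, and let $V_S^\circ$ be the set of configurations of distinct points. We omit the index $S$ when it is the whole set. Thus $a$ is the total weight.

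The mixed braid group is $B=\pi_1(V^\circ/\Sigma)$. Let $\tau\in B$ be the central full twist. Let $s_{ij}$ be a positive meridian of the locus $z_i=z_j$; it is a half twist if $i,j$ have the same colour, and a full twist otherwise. We always assume Mostow's integrality condition: \emph{whenever $i\neq j$ and $a_i+a_j<1$, the number
\[
e_{ij}=\begin{cases}2/(1-a_i-a_j)&\text{if $i,j$ have the same colour,}\\
1/(1-a_i-a_j)&\text{otherwise}\end{cases}
\]
is an integer.} There is no condition on $a$.

\begin{defn}
For each pair of colours represented by such $i,j$, take $e_{ij}$ indeterminates $u_{ij,m}$, and let $R$ be the Laurent polynomial ring over $\ZZ$ in all of them. The group $G$ is the quotient of $B$ by the relations $s_{ij}^{e_{ij}}=1$. The \emph{generic Hecke algebra} $H$ is the quotient of $RB$ by the relations $\prod_m(s_{ij}-u_{ij,m})=0$.
\end{defn}

\begin{thm}\label{main}
There is a set-theoretic section of $B\to G$ whose image is an $R$-basis of $H$.
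\end{thm}

\begin{ex}
Let $k\geq3$. One colour, of weight $1/2-1/k$, gives $G_n(k)$ and $H_n(k)$. The cases $k=2$ and $n=2$ of the theorem in the introduction are classical. Adding one strand of a second colour, of weight $1/2+1/k-1/l$ with $l\geq2$, gives the Artin groups of type $B$ with relations of degrees $k$ and $l$. The finite groups in this second family include $G_5$, $G_{10}$, $G_{18}$ and $G_{26}$.
\end{ex}

\subsection{The finite and the Euclidean quotients}

For $|S|\geq2$ and $a_S\leq1$, put
\[
\omega_S=\prod_{i\in S}(\z-z_i)^{-a_i}\,d\z,\qquad \rho_S=\prod_{i\in S}|\z-z_i|^{-2a_i}.
\]
The \emph{periods} are the integrals of $\omega_S$ between the points $z_i$. We use two results of Deligne--Mostow theory \cite{DM,Mos}; see also \cite{Thu,Loo,CHL}.

\smallskip\noindent\textbf{(DM1)} \emph{If $a_S<1$, the monodromy group $W_S$ of the periods is a finite complex reflection group, and the periods induce an isomorphism $V_S/\Sigma_S\to\CC^{|S|-1}/W_S$. The reflecting hyperplanes correspond to the loci $z_i=z_j$ and have orders $e_{ij}$.}

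\smallskip
A \emph{cluster} of a configuration is a maximal set of at least two coinciding points. Let $\cX\subset V/\Sigma$ be the open set where all clusters have weight less than $1$. Near a configuration with clusters $S_1,\dots,S_q$, we take as coordinates the periods of each cluster, the barycentres of the clusters and the positions of the other points. By (DM1) this makes $\cX$ a complex orbifold with local group $\prod W_{S_j}$. Its orbifold fundamental group is $G$. If $a\geq1$, we put $M=\cX/\CC^\times$, an orbifold with fundamental group $G/\langle\tau\rangle$. We define $\cX_S$ and $M_S$ in the same way for a subset $S$. In any chart or cover, the hypersurfaces above the loci $z_i=z_j$ are called \emph{mirrors}.

\smallskip\noindent\textbf{(DM2)} \emph{If $a_S=1$, the periods identify the compact orbifold $M_S$ with the quotient of an affine space $\CC^{|S|-2}$ by a discrete group acting by Euclidean isometries.}

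\smallskip
We identify a covector $\sum p_i\,dz_i$ with the rational function $\varphi=\sum p_i/(\z-z_i)$. The covectors on $V_S^\circ$ are those with $\varphi=O(\z^{-2})$ at infinity. The covectors on $V_S^\circ/\CC^\times$ are those with $\varphi=O(\z^{-3})$. Integrals without a specified domain are over $\CC$, for Lebesgue measure.

\begin{lem}\label{flat}
Put $\|\varphi\|_S^2=\int|\varphi|^2/\rho_S$, for covectors on $V_S^\circ$ if $a_S<1$, and on $V_S^\circ/\CC^\times$ if $a_S=1$.
\begin{itemize}
\item[(i)] The dual metric has constant coefficients in the period coordinates.
\item[(ii)] For $a_S=1$, define a function $A$ on $V_S^\circ$ by $\int_{|\z|\leq y}\rho_S=2\pi(A+\log y)+o(1)$ as $y\to\infty$. The covector $\psi_A=-2\pa A$ equals $\z^{-2}+O(\z^{-3})$, and $\int\psi_A\bar\varphi/\rho_S=0$ for all $\varphi=O(\z^{-3})$. The form $\pa\pb A$ has constant coefficients in the periods.
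\end{itemize}
\end{lem}

\begin{proof}
The function $\mu=\bar\varphi/\rho_S$ is locally in $L^p$ for some $p>2$, and at infinity it has an expansion in homogeneous terms of negative degree. So there is a continuous solution of $X_{\zb}=\mu$ with $X=o(\z)$ and $X_\z\to0$ at infinity. Let $v$ be the tangent vector with $v_i=X(z_i)$. By Stokes' formula, $\int\psi\mu=-\pi\psi(v)$ for every covector $\psi$ on $V_S^\circ$. Thus $v$ is dual to $\varphi$, up to a constant.

The function $X_\z+\sum a_i(v_i-X)/(\z-z_i)$ is holomorphic off the $z_i$, is locally square integrable, and tends to $0$ at infinity. Hence it is zero. Writing $\omega_S=w\,d\z$, this gives
\[
\pa_v\omega_S+d(Xw)=\overline{(\varphi/w)}\,d\zb,\qquad \pa_v\rho_S+\pa_\z(X\rho_S)=0 .
\]
So the derivatives of the periods along $v$ are the periods of $\overline{(\varphi/w)}\,d\zb$. By Riemann's bilinear relation, the square norm $\|\varphi\|_S^2$ of this closed form is a fixed Hermitian form in its periods. This proves (i).

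Integrating the second identity gives $\pa_vA=0$, which is the stated orthogonality. The leading term of $\psi_A$ follows from $A(\lambda z)=A(z)-\log|\lambda|$. Finally, cut the plane along a tree of flat segments joining the $z_i$, and develop it by the primitive $\log\z+o(1)$ of $\omega_S$. We get a half cylinder bounded by a polygonal line. Its vertices are $w_0$ plus linear combinations of the periods, where $w_0$ is holomorphic in $z$. The area formula for polygons shows that $A+\operatorname{Re}w_0$ is a real quadratic polynomial in the periods.
\end{proof}

\section{The Weil--Petersson metric}

In this section and the next, $a>1$. We construct a negatively curved metric on $M$ and describe its completion.

\subsection{Some preliminaries}

For $z\in V^\circ$ there is a unique metric $\rho|d\z|^2$ of curvature $-1$ with a cusp at infinity and a cone point of angle $2\pi(1-a_i)$ at $z_i$, or a cusp if $a_i=1$ \cite{Hei}. The \emph{Weil--Petersson metric} $g$ on $V^\circ/\CC^\times$ is dual to
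\[
\|\varphi\|^2=\int|\varphi|^2/\rho .
\]

We use the following comparison principle, where $\kappa>0$. If $\rho'$ has curvature at most $-\kappa$ and $\rho'/\rho$ is bounded, then $\kappa\rho'\leq\rho$. If $\rho'$ has curvature at least $-\kappa$ and $\rho/\rho'$ is bounded, then $\rho\leq\kappa\rho'$. In each case the positive part of the logarithm of the ratio is a bounded subharmonic function on a punctured sphere. It is therefore constant, and it is zero because it is strictly subharmonic where it is positive.

\begin{lem}\label{lower}
Let $a_S>1$. Suppose that $|z_i|\leq K$ for $i\in S$, and that two of these points are at distance at least $1/K$. Fix a small $\kappa>0$ and put $b_i=(1+\kappa)a_i/a_S$. Then
\[
\rho\geq c\prod_{i\in S}|\z-z_i|^{-2b_i},
\]
where $c>0$ depends only on $K$, $\kappa$ and the weights. In particular, a covector with poles at these points and with bounded residues has bounded norm.
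\end{lem}

\begin{proof}
Choose $\kappa<1/2$ so small that $b_i<a_i$ and that every proper subset of $S$ has $b$-weight less than $1$. Let $\rho_1$ be the product in the statement, and put $f=(1+|\z|)^\kappa\rho_1$. By H\"older's inequality $f$ is uniformly bounded in $L^p$ for some $p>1$, and $f=O(|\z|^{-2-\kappa})$. Its logarithmic potential $w$, with $\Delta w=2f$, satisfies $-C\leq w\leq C\log(2+|\z|)$. For a small fixed $\eps$, the metric $\frac\eps2\rho_1e^{\eps w}$ has curvature at most $-1$. The comparison principle gives the inequality. The last assertion follows by integration, since $\varphi=O(\z^{-3})$.
\end{proof}

\subsection{The curvature}

The formula below is Wolpert's \cite{Wol1} for cusps, and is proved in \cite{ST} for weights greater than $1/2$. We follow the method of horizontal lifts used there. The new point is the vanishing of the boundary terms for small weights.

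Until the end of \S\ref{light} we rescale $\rho$ so that $\lambda=\log\rho$ satisfies $\lambda_{\z\zb}=\rho$, and we ignore positive constant factors in $g$. Let $\mathcal G=(1-\rho^{-1}\pa_\z\pa_{\zb})^{-1}$. It is a positive operator on $L^2(\rho)$, with a positive symmetric kernel.

Take local holomorphic coordinates on the slice $z_1=0$, $z_2=1$, with derivatives $\pa_k$ and $\pb_k$. Put
\begin{gather*}
X_k=-\lambda_{k\zb}/\rho,\qquad D_k=\pa_k+X_k\pa_\z,\qquad \mu_k=\pa_{\zb}X_k,\\
\varphi_k=\rho\bar\mu_k=-\pb_k\big(\lambda_{\z\z}-\tfrac12\lambda_\z^2\big),\qquad
c_{k\bar l}=\lambda_{k\bar l}-\rho X_k\bar X_l .
\end{gather*}

\begin{prop}\label{curv}
The metric $g_{i\bar j}=\int\mu_i\bar\mu_j\rho$ is K\"ahler. At the centre of a system of normal coordinates,
\begin{equation}\label{eq:curv}
\pa_k\pb_lg_{i\bar j}=\int\big(\mathcal G(\mu_k\bar\mu_l)\,\mu_i\bar\mu_j+\mathcal G(\mu_i\bar\mu_l)\,\mu_k\bar\mu_j\big)\rho .
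\end{equation}
\end{prop}

\begin{proof}
We first describe the singularities. Trivialise the family by maps that are translations near the singular points. Write $\rho=e^v\rho_0$, where $\rho_0$ is a fixed standard hyperbolic cone or cusp near each of them. By the maximum principle, the linearised equation for $v$ is invertible on bounded functions. So $v$ depends smoothly on the parameters (compare \cite[\S2]{ST}). The same is then true of the developing map on a small circle, and hence of a holomorphic coordinate in which $\rho$ is standard. It follows that, near a point of weight $\alpha<1$ and in the translated coordinate $w$,
\begin{equation}\label{eq:exp}
\lambda=-2\alpha\log|w|+\text{a smooth function of $w$, $|w|^{2-2\alpha}$ and the parameters.}
\end{equation}
At a cusp the first term is $-2\log(|w|\,|\log|w||)$, and $|w|^{2-2\alpha}$ is replaced by $1/\log|w|$.

The function $\lambda_{\z\z}-\frac12\lambda_\z^2$ is rational in $\z$, and its double poles have constant coefficients. Hence $\varphi_j$ is a covector. By \eqref{eq:exp} we have $X_k(z_m)=\pa_kz_m$, so $\int\varphi\mu_k=-\pi\varphi(\pa_k)$ for every covector $\varphi$. This gives $g_{i\bar j}=\int\varphi_j\mu_i$ and $\pb_lg_{i\bar j}=\int(\pb_l\varphi_j)\mu_i$. The last expression is symmetric in $j$ and $l$, so $g$ is K\"ahler. At the centre of normal coordinates $\pb_l\varphi_j=0$. Therefore $\Psi=\pa_k\pb_l\varphi_j=D_k\bar D_l\varphi_j$ is a covector there, and $\pa_k\pb_lg_{i\bar j}=\int\Psi\mu_i$.

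Differentiating $\lambda_{\z\zb}=\rho$ gives
\[
D_k\rho=-\rho\,\pa_\z X_k,\qquad \rho\,\bar D_lX_k=-\pa_{\zb}c_{k\bar l},\qquad
\pa_\z\pa_{\zb}c_{k\bar l}=\rho\,(c_{k\bar l}-\mu_k\bar\mu_l).
\]
As $c_{k\bar l}$ is bounded, it equals $\mathcal G(\mu_k\bar\mu_l)$. Put $P=\rho^{-1}\pa_{\zb}c_{k\bar l}$ and $Q=\rho^{-1}\pa_\z c_{k\bar j}$. The three identities give
\[
D_k\varphi_j=-2(\pa_\z X_k)\varphi_j-\rho Q_\z,\qquad
\pa_{\zb}(\rho Q_\z)=-\rho\,\pa_\z(\mu_k\bar\mu_j).
\]
Commuting $D_k$ and $\bar D_l$, we get
\[
\Psi=P\,\pa_\z\varphi_j+2P_\z\varphi_j+2\mu_k\bar\mu_l\varphi_j-\bar D_l(\rho Q_\z).
\]
Multiply by $\mu_i$ and apply the Leibniz rule, using that $\rho\mu_i$ is antiholomorphic in $\z$. The terms $\rho\mu_i\bar\mu_j\mu_k\bar\mu_l$ cancel, and we obtain
\begin{gather*}
\Psi\mu_i=\rho\,(c_{k\bar l}\,\mu_i\bar\mu_j+c_{i\bar l}\,\mu_k\bar\mu_j)+\pa_\z F_1+\pa_{\zb}F_2,\\
F_1=\varphi_j(\mu_k\pb_lX_i-\mu_i\pb_lX_k)-\pb_l(\bar\varphi_iQ),\qquad F_2=\rho\,Q_\z\,\pb_lX_i .
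\end{gather*}

It remains to show that the integral of $F_1d\zb-F_2d\z$ over a small circle around each singular point tends to $0$. Passing to the translated coordinate $w$ changes this form by a constant multiple of $d(\bar\varphi_iQ)$, so we may compute in that coordinate.

If $\alpha<1/2$, then \eqref{eq:exp} gives $X_k=\mathrm{const}\cdot|w|^{2\alpha}+O(|w|)$ and $\pa_wc_{k\bar j}=\mathrm{const}\cdot|w|^{2\alpha}/w+O(1)$, and these expansions may be differentiated. Hence
\[
F_1=\mathrm{const}\cdot|w|^{4\alpha-2}+O(|w|^{2\alpha-1}),\qquad
F_2=\mathrm{const}\cdot|w|^{4\alpha}w^{-2}+O(|w|^{2\alpha-1}).
\]
The leading terms are even in $w$, so they contribute nothing. The integral over $|w|=\eps$ is thus $O(\eps^{2\alpha})$. If $1/2\leq\alpha<1$, then $X_k$ and $Q$ are $O(|w|)$, and $F_1,F_2=O(|w|^{1-2\alpha})$. At a cusp, including infinity, the integral is $O(|\log\eps|^{-2})$.
\end{proof}

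\subsection{The case of clusters of weight less than 1}\label{light}

\begin{prop}\label{C1}
The metric $g$ extends to a $C^1$ orbifold metric on $M$. Near each point of $M$, its sectional curvatures off the mirrors are bounded above by a negative constant.
\end{prop}

\begin{proof}
All estimates are uniform near a fixed configuration, with clusters $S_1,\dots,S_q$.

\emph{Step 1: $g$ is comparable to a Euclidean metric in the orbifold chart.} Let $U_j$ be a small fixed disc around the $j$th cluster. Near $\pa U_j$ we have $\rho\asymp1$, by the Schwarz lemma and Lemma \ref{lower}. The function $\log(\rho/\rho_{S_j})$ is subharmonic on $U_j$, so it is uniformly bounded above. Its Laplacian is then uniformly bounded in some $L^p$ with $p>1$, so it is also bounded below. Thus $\rho\asymp\rho_{S_j}$ on $U_j$.

Write a covector as $\varphi=\psi_0+\sum\psi_j$, where $\psi_j$ is a covector on $V_{S_j}$, and $\psi_0$ involves only the barycentres and the other points. Cauchy's formula on annuli bounds the coefficients of $\psi_0$, and the values of $\psi_j$ on $\pa U_j$, by $C\|\varphi\|$. It also bounds these values by $C\|\psi_j\|_{S_j}$. It follows that $\|\varphi\|^2\asymp|\psi_0|^2+\sum\|\psi_j\|_{S_j}^2$. We conclude by Lemma \ref{flat}(i).

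\emph{Step 2: the upper bound.} We recall Wolpert's argument. Let $\mu,\nu$ correspond to two tangent vectors, and put $f=\mu\bar\nu$. By \eqref{eq:curv}, the curvature of the real plane that they span is a negative multiple of
\[
\langle\mathcal Gf,f\rangle+\langle\mathcal G|\mu|^2,|\nu|^2\rangle-2\operatorname{Re}\langle\mathcal Gf,\bar f\rangle .
\]
By the Cauchy--Schwarz inequality,
$|\langle\mathcal Gf,\bar f\rangle|\leq\langle\mathcal Gf,f\rangle\leq\langle\mathcal G|\mu|^2,|\nu|^2\rangle$.
So the expression is nonnegative, for any positive operator with a nonnegative symmetric kernel in place of $\mathcal G$.

Let $\chi$ be a cut-off function that vanishes near the cusps and equals $1$ outside small neighbourhoods of them. We choose it so that the Hermitian form $\int\chi\mu\bar\nu\rho$ is at least $g/2$. Near the support of $\chi$, the density $\rho$ is bounded in $L^p$. By Harnack's inequality for a Dirichlet Green function, the kernel of $\mathcal G$ is therefore at least $c\,\chi\otimes\chi$ for some $c>0$. Also
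\[
\langle\mathcal Gf,f\rangle\geq|\langle f,\chi\rangle|^2\Big/\int(|\chi_\z|^2+\rho\chi^2).
\]
For small $c$ the previous argument thus applies to $\mathcal G-c\,\chi\otimes\chi$. The term $c\,\chi\otimes\chi$ contributes a tensor of constant negative holomorphic curvature for the form $\int\chi\mu\bar\nu\rho$. This proves the upper bound.

\emph{Step 3: the curvature is $O(\log(1/\delta))$, where $\delta=\min(1/2,\min_{i\neq j}|z_i-z_j|)$.} Let $\|\varphi\|=1$ and $\mu=\bar\varphi/\rho$. By Cauchy's formula and the Schwarz lemma, the residues of $\varphi$ are $O(1/\delta)$. The density $|\mu|^2\rho$ has mass $1$, and by Lemma \ref{lower} it has norm $O(\delta^{-2})$ in some $L^p$. Its logarithmic potential on a large fixed disc is therefore $O(\log(1/\delta))$. Outside a smaller disc containing all the points, $\mu$ is bounded. Subtracting a cut-off of this potential from $\mathcal G|\mu|^2$ and applying the maximum principle, we get $\mathcal G|\mu|^2=O(\log(1/\delta))$. Now use \eqref{eq:curv}.

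\emph{Step 4: regularity.} In the chart, $\log(1/\delta)$ lies in $L^p$ for all finite $p$. The function $\log\det g$ is bounded, and off the mirrors its complex Hessian is minus the Ricci form. Complex hypersurfaces are removable for bounded solutions of Poisson's equation. So $\log\det g$ lies in $W^{2,p}$ for all finite $p$, and hence in $C^{1,\gamma}$.

The bounded K\"ahler form extends as a closed current. Its local potential $\Phi$ has bounded Laplacian and solves $\det\Phi_{i\bar j}=\det g$ almost everywhere. As in \cite{Wan}, Step 1 lets us write this as a concave uniformly elliptic equation with right-hand side in $C^{1,\gamma}$. Being in $W^{2,p}$ for all finite $p$, the potential is a viscosity solution. The theorem of Evans, Krylov and Caffarelli \cite{CC} gives $\Phi\in C^{2,\gamma}$ for some $\gamma>0$. Schauder estimates for the difference quotients of the original equation then give $\Phi\in C^{3,\gamma}$.
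\end{proof}

\begin{cor}\label{smooth}
For every positive continuous function $\eps$ on $M$, there is a smooth Hermitian orbifold metric of negative sectional curvature within a factor $1+\eps$ of $g$.
\end{cor}

\begin{proof}
The curvature tensor is a constant linear expression in the second derivatives of the metric, plus a continuous function of its $1$-jet. Since $g$ is $C^1$ and the mirrors have real codimension $2$, the distributional curvature has no part supported on the mirrors. In a chart, the curvature of an invariant mollification of $g$ therefore differs from the mollified curvature by a term tending uniformly to $0$. Patch these mollifications by a locally finite partition of unity. The additional terms also tend to $0$, because all the mollifications converge to $g$ in $C^1$.
\end{proof}

\subsection{The case of clusters of weight at least 1}

We return to curvature $-1$. Call $S$ \emph{heavy} if $2\leq|S|<n$ and $a_S\geq1$. Let $c_S$ be the barycentre of the points $z_S=(z_i)_{i\in S}$, and put
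\[
L_S=\log\Big(\min_{j\notin S}|z_j-c_S|\Big/\diam z_S\Big).
\]
If a sequence leaves every compact subset of $M$, then some $L_S$ tends to infinity along a subsequence.

The \emph{outer configuration} consists of the points outside $S$ and of $c_S$, which gets weight $1$ and a new colour. We write $\rho_\out$ for its hyperbolic metric and $g_\out$ for its Weil--Petersson metric. If $a_S>1$, we write $\rho_\ins$ and $g_\ins$ for those of $z_S$.

Fix $K$. Choose a translation invariant linear form $f$ in the outer configuration, with coefficients bounded by $K$, and normalise by $c_S=0$, $f=1$. We consider configurations with $|z_j|\geq1/K$ for all $j\notin S$, and $|z_j|\leq K$ for the points occurring in $f$.
\begin{itemize}
\item If $a_S>1$, choose also a linear form $t$ on $V_S$ with coefficients bounded by $K$, and assume $\diam z_S\leq K|t|$. Put $L=-\log|t|$ and $g_T=g_\out+g_\ins$. The \emph{normal coordinate} is $t\in\CC^\times$.
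\item If $a_S=1$, put $L=A(z_S)$ and $g_T=g_\out$. The normal coordinate is $z_S\in\cX_S$.
\end{itemize}
In both cases $L=L_S+O(1)$. We call the region where $L$ is large a \emph{product chart}.

A \emph{horn} is a space $\cH=(0,\infty)\times N$, where $N=\RR^{2d}\times\RR$, with the metric
\[
g_\cH=dr^2+r^4|d\xi|^2+r^6\vartheta^2,\qquad \vartheta=d\theta+\tfrac12\Omega(\xi,d\xi).
\]
Here $\Omega$ is a constant alternating form. The translations of the corresponding Heisenberg group $N$ are isometries. The map $(r,\xi,\theta)\mapsto(\kappa r,\xi/\kappa,\theta/\kappa^2)$ multiplies lengths by $\kappa$.

\begin{prop}\label{product}
The universal orbifold cover of the normal factor of a product chart is the part $r<r_0$ of a horn, where $r$ is a constant multiple of $L^{-1/2}$. Its mirrors are defined by conditions on $\xi$ alone. Uniformly in the chart,
\[
g=(1+O(r^2))\,(g_T+g_\cH).
\]
\end{prop}

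\begin{proof}
Put $s=-\log|\z|$. The \emph{neck} is the region $s_0\leq s\leq L-s_0$, for a large fixed $s_0$. Put $\Lambda=L$ if $a_S>1$, and $\Lambda=2L$ if $a_S=1$. Let
\[
m(s)=\frac{(\pi/\Lambda)^2}{\sin^2(\pi s/\Lambda)},\qquad F(s)=s^2m(s).
\]
The function $m$ is the density of a hyperbolic collar in the coordinate $\log\z$. We cut off $\log F$ so that $F=1$ for $s\leq s_0$.

\emph{Step 1: the metric $\rho$.} For $s\geq s_0$ we have $|\z|^2\rho_\out=(s+O(1))^{-2}$. The upper bound is the Schwarz lemma. The lower bound holds at $s=s_0$ by Lemma \ref{lower}, and then everywhere by the maximum principle. Since $(\log F)''=2(F-1)/s^2$ and $F-1=O(s^2/L^2)$, the metric $F(s)\rho_\out$ has curvature $-1+O(1/L)$ for $s\leq3L/4$.

If $a_S>1$, the same holds for $F(L-s)\rho_\ins$ on $s\geq L/4$.

If $a_S=1$, cut off $m$ so that it is the constant $(\pi/2L)^2$ for $s\geq L-s_0$. In the coordinate $x=e^L\z$, the density $L^2(2m\rho_S-\Delta\log m)$ on $s\geq L/4$ is bounded in some $L^p$ and is $O(|x|^{-3})$. Its logarithmic potential $w$ is $O(\log(2+|x|))$. So $e^{w/L^2}m\rho_S=(1+O(1/L))\,m\rho_S$ has curvature $-1+O(1/L)$.

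In both cases, on $L/4\leq s\leq3L/4$ the logarithm of the ratio of the outer and inner models is $O(1/L)$. In the coordinate $\log\z$ its Laplacian is $O(L^{-3})$, so its gradient on the middle third is $O(L^{-2})$. Interpolating the logarithms of the two models over the middle third thus gives a metric of curvature $-1+O(1/L)$ with the same singularities as $\rho$. By the comparison principle, $\rho$ equals the outer model on $s\leq L/2$, and the inner model on $s\geq L/2$, up to a factor $1+O(1/L)$.

\emph{Step 2: the covectors.} If $a_S=1$, choose for this computation a form $t$ with $|t|\asymp\diam z_S$ at the given point. Every covector is uniquely $\varphi_\out+\varphi_\ins+P\psi$. Here $\varphi_\out$ and $\varphi_\ins$ are pulled back from the outer and inner configurations modulo affine maps, $P\in\CC$, and $\psi=d\log(t/f)$. The pull-back spreads the pole of $\varphi_\out$ at $c_S$ over the points of $S$, with an effect on norms that is exponentially small in $L$.

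Suppose that $\varphi_\out$ has norm $1$ for $\rho_\out$, and that $\varphi_\ins$ has norm $1$ for $\rho_\ins$, or for $\rho_S$ if $a_S=1$. By Cauchy's formula, on the neck
\[
\z^2\varphi_\out=O(e^{-s}),\qquad \z^2\varphi_\ins=O(e^{s-L}),\qquad
\z^2\psi=1+O(e^{-s}+e^{s-L}).
\]
Beyond each end of the neck, $\psi$ has bounded residues in the coordinate $\z$ or $x$. So its norm there is bounded, for $\rho_\out$, $\rho_\ins$ or $\rho_S$, by Lemma \ref{lower} or directly. Each of $\varphi_\out$ and $\varphi_\ins$ is exponentially small beyond the opposite end. Step 1 now gives
\[
\|\varphi_\out\|^2=1+O(1/L),\qquad \langle\varphi_\out,\psi\rangle=O(1),\qquad
\langle\varphi_\out,\varphi_\ins\rangle=O(e^{-L/2}).
\]
Here and below, inner products are computed with the two models; this changes the norm of any covector only by a factor $1+O(1/L)$.

If $a_S>1$, the same estimates hold for $\varphi_\ins$, and
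\[
\|\psi\|^2=2\pi\int_0^Lds/m+O(L^2)=L^3/\pi+O(L^2).
\]
Hence $g=(1+O(1/L))(g_T+\pi L^{-3}|d\log t|^2)$. The last term is a horn metric with $d=0$.

If $a_S=1$, the integral of $(d\log t)\,\bar\varphi_\ins/\rho_S$ is bounded. By Lemma \ref{flat}(ii), $d\log t-\psi_A$ is therefore an inner covector of bounded norm $\|\cdot\|_S$. Replace $d\log t$ by $\psi_A$ in the definition of $\psi$. The estimates above remain valid. Up to the common factor $(2L/\pi)^2$, we get
\[
\|\varphi_\ins\|^2=1+O(1/L),\qquad\langle\psi,\varphi_\ins\rangle=O(1/L),\qquad\|\psi\|^2=\pi L+O(1).
\]
Let $g_0$ be the flat metric of Lemma \ref{flat}(i). The normal part of $g$ is then
\[
\frac{\pi^2}{4A^2}\,g_0+\frac{\pi}{4A^3}\big(dA^2+(2\operatorname{Im}\pa A)^2\big).
\]
Up to sign, $2\operatorname{Im}\pa A$ is a connection form for the rotations of $z_S$. By (DM2) and Lemma \ref{flat}(ii), it has constant curvature over $\CC^{|S|-2}$. So this is a horn metric with $d=|S|-2$.
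\end{proof}

A point of the completion that does not lie in $M$ is a \emph{boundary point}. We use the same term on the ordered space $V^\circ/\CC^\times$. For a boundary point $p$, let $\cS(p)$ be the set of heavy $S$ such that $L_S\to\infty$ along some sequence converging to $p$. It is not empty, and $\cS(q)\subset\cS(p)$ for $q$ near $p$.

Call a point of the completion of $V^\circ/\CC^\times$ \emph{conical} if it has a basis of neighbourhoods $U_1\supset U_2\supset\cdots$ whose parts $U_j^\circ$ in $V^\circ/\CC^\times$ have the following properties. They are connected and have the same fundamental group, this group injects into $\pi_1(V^\circ/\CC^\times)$, and the diameters of their universal covers tend to $0$.

\begin{cor}\label{completion}
\mbox{}
\begin{itemize}
\item[(i)] If $S\in\cS(p)$, a neighbourhood of $p$ lies in the completion of a product chart for $S$, with $r(p)=0$. The chart is compatible with the orbifold structure.
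\item[(ii)] The completion of $V^\circ/\CC^\times$ is compact, and all its points are conical.
\end{itemize}
\end{cor}

\begin{proof}
Take a sequence with $L_S\to\infty$. Pass to a subsequence along which the inner points converge at the scale of $\diam z_S$, and the outer points converge in $\CC^\times\cup\{\infty\}$ at the scale of the nearest one. Group the points according to their limits. Let $f$ be the barycentre of an outer group with finite limit, minus $c_S$. If $a_S>1$, let $t$ be the difference of the barycentres of two inner groups.

While these groups stay apart, $f$ and $t$ are holomorphic in the orbifold charts, and we obtain a product of orbifolds. By Lemma \ref{lower}, the normalised positions have bounded differentials for $g_T$ as long as they are bounded. By Proposition \ref{product}, a path from a point of our sequence therefore needs a definite length to leave the product chart. This proves (i).

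We prove (ii) by induction on the number of points; with two points the space is a point. By induction, the tangential projections of the sequence above have a Cauchy subsequence. Since $r\to0$, so does the sequence itself. This proves compactness.

By Step 1 of Proposition \ref{C1}, a point over $M$ has neighbourhoods that are bi-Lipschitz to products of flat cones, so it is conical. At a boundary point, take the product of the neighbourhoods given by induction and of the set $r<\eps$. The universal cover of the last factor, with its mirrors removed, has diameter at most $2\eps$: any fixed path in $N$ becomes arbitrarily short when $r$ is small. In both cases, injectivity on fundamental groups is seen by forgetting strands and computing linking numbers.
\end{proof}

\section{Existence and uniqueness of geodesics}

From now on $g$ denotes the smooth metric of Corollary \ref{smooth}, with $\eps\leq1/\max(1,L_S)$ for all heavy $S$. Proposition \ref{product} and Corollary \ref{completion} remain true for it. In this section we show that a geodesic can approach the boundary only by making a long move in $N$, which is impossible in a bounded family.

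\begin{lem}\label{horn}
Along a geodesic of a horn, $r$ is convex. Suppose that a geodesic has speed $v>0$ and that $\dot r(0)=0$. Then it is defined on $\RR$, and $\dot r\to\pm v$ as $t\to\pm\infty$. Its $N$-coordinate has two distinct limits at $\pm\infty$.
\end{lem}

\begin{proof}
Put $J=r^6\vartheta(\dot\gamma)$ and $P=r^4\dot\xi$. The Euler--Lagrange equations say that $J$ and $P+J\Omega(\xi,\cdot)$ are constant, and that $\ddot r=2|P|^2r^{-5}+3J^2r^{-7}$. It follows that $|P|$ is constant, and $\dot r^2=v^2-|P|^2r^{-4}-J^2r^{-6}$. This gives everything except that the limits are distinct.

Suppose that the two limits of $\xi$ agree. Pairing the conserved covector with $\dot\xi$ and integrating over $\RR$ gives $\int P\cdot\dot\xi+J\int\Omega(\xi,\dot\xi)=0$. Therefore
\[
J\big(\theta(+\infty)-\theta(-\infty)\big)=\int_\RR r^6\vartheta(\dot\gamma)^2+\frac12\int_\RR r^4|\dot\xi|^2>0.\qedhere
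\]
\end{proof}

Consider a smooth family of geodesics $\gamma_s\colon[0,1]\to M$, $0\leq s<1$, whose endpoints move with bounded speed and converge in $M$. The norm of a Jacobi field is convex, so $|\pa_s\gamma_s(t)|$ is bounded. Hence $\gamma_s$ converges uniformly to a path $\gamma_1$ in the completion.

\begin{prop}\label{noescape}
The path $\gamma_1$ lies in $M$.
\end{prop}

\begin{proof}
Suppose not, and let $p=\gamma_1(t_*)$ be the first boundary point on $\gamma_1$. Among all counterexamples, choose one with $|\cS(p)|$ minimal. Take $S\in\cS(p)$ and a product chart at $p$. On a small fixed interval $[t_*-\eps,t_*+\eps]$, and for $s$ near $1$, write $\gamma_s=(b,\nu)$. Here $b$ is the tangential part, and $\nu$ is the normal part, lifted to the horn continuously in $s$. Both have bounded speed. The constants below do not depend on $s$.

\emph{Step 1: $\nu$ is almost a geodesic.} Fix a small $\eta>0$. Let $I$ be an interval on which $\nu$ has length at most $\eta r$, where $r$ is its initial level. Let $\nu'$ be the horn geodesic on $I$ with the same ends. For $t\in I$, join $\gamma_s(t)$ to $(b(t),\nu'(t))$ by the short segment in the normal factor.

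We deform this segment into a geodesic of $M$ by moving the endpoint of a geodesic issued from $\gamma_s(t)$ along it. All these geodesics have length at most $C\eta r$. So a boundary point $q$ on a limit of them would satisfy $\cS(q)\subset\cS(p)\setminus\{S\}$, which minimality excludes. The deformation can thus be completed. We get $(b,\nu')=\exp_{\gamma_s}Z$ for a vector field $Z$ vanishing at the ends of $I$.

The energy of $\exp_{\gamma_s}(uZ)$ is convex in $u$ and critical at $u=0$. Hence $\gamma_s$ has no more energy on $I$ than $(b,\nu')$. Let $\ell$ be the length of $\nu'$. Proposition \ref{product} gives
\begin{equation}\label{eq:almost}
\int_I|\dot\nu|^2\leq\ell^2/|I|+Cr^2|I| .
\end{equation}

\emph{Step 2: a polygon.} Starting at $t_*-\eps$, cut the interval into successive pieces on which $\nu$ has length $\eta r_j/3$, where $r_j$ is the initial level of the $j$th piece. Discard the last, incomplete, piece. Replace $\nu$ on each piece by a horn geodesic, of duration $h_j$ and speed $v_j$.

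Apply \eqref{eq:almost} to two consecutive pieces. Since the $j$th piece has energy at least $cr_j^2/h_j$, each neighbouring piece, including the discarded one, has duration at most $Ch_j$. The energy of two consecutive edges exceeds that of the geodesic with the same ends by at least $ch_j$ times the square of the jump of the velocity. So this jump is at most $Cr_j$. Applied to one piece, \eqref{eq:almost} gives $r_j\leq Ch_j(v_j+r_j)$. We draw two conclusions.
\begin{itemize}
\item[(a)] The numbers $w_j=v_j+r_j$ satisfy $|w_j-w_{j-1}|\leq Ch_jw_j$. The first is bounded below, because $\gamma_1(t_*-\eps)\in M$. Hence all are bounded below. So there is $c_1>0$ such that $v_j\geq c_1$, and $h_j\leq Cr_j$, whenever $r_j\leq c_1$.
\item[(b)] Along the polygon, $\dot r$ is nondecreasing on each edge, and it drops by at most $Ch_j$ at the $j$th vertex.
\end{itemize}
Fix $\eps_1>0$ very small compared with $\eps$ and $c_1$. For $s$ near $1$ we have $r\leq C\eps_1$ on the interval $|t-t_*|\leq2\eps_1$. By (a), the discarded piece does not meet this interval.

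\emph{Step 3: rescaling.} Let $t_s$ minimise $r+(t-t_*)^2$ along the polygon on this interval, and let $\delta_s$ be the level at $t_s$. Then $t_s\to t_*$ and $\delta_s\to0$, and both one-sided derivatives of $r$ at $t_s$ tend to $0$. Translate the $N$-coordinate at $t_s$ to the origin, and dilate the horn and the time by $1/\delta_s$. The jumps of the velocity tend to $0$. So a subsequence of the polygons converges, on compact time intervals, to a geodesic of speed $v\geq c_1$ with $r(0)=1$ and $\dot r(0)=0$. Let $q_-\neq q_+$ be its limits in $N$, given by Lemma \ref{horn}.

At the rescaled times $\pm t_0$, with $t_0$ large, we have $\pm\dot r\geq3c_1/4$. By (b), the inequality $\pm\dot r\geq c_1/2$ persists up to the original times $t_*\pm\eps_1$. In rescaled coordinates $|\dot\xi|\leq Cr^{-2}$ and $|\vartheta|\leq Cr^{-3}$, so on these two portions the $N$-coordinate moves by $O(1/t_0)$. Hence the rescaled $N$-coordinates at the times $t_*\pm\eps_1$ converge to $q_\pm$. As $\delta_s\to0$, the original $N$-coordinates at these two times cannot both stay bounded.

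On the other hand, the same inequality shows that $r>0$ at $\gamma_1(t_*\pm\eps_1)$. The paths $s\mapsto\gamma_s(t_*\pm\eps_1)$ have bounded speed, so their $N$-coordinates converge. Those of the polygon differ from them by a bounded amount. This is a contradiction.
\end{proof}

\begin{thm}\label{convex}
Let $a>1$. The universal orbifold cover $Y$ of $M$ is a contractible manifold. Any two of its points are joined by a unique geodesic, and $Y$ is a $\mathrm{CAT}(0)$ space.
\end{thm}

\begin{proof}
The exponential map at a point of $M$ is defined on a star-shaped open subset of the tangent space of a chart. Since the curvature is negative, it is a local diffeomorphism of orbifolds that does not decrease lengths. By Proposition \ref{noescape}, it lifts all smooth paths. It is therefore an orbifold covering, and its domain is $Y$. So for every $x\in Y$, the map $\exp_x$ is a diffeomorphism from a star-shaped set onto $Y$. The assertions follow as in the Cartan--Hadamard theorem.
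\end{proof}

For $a=1$, we give $M$ its flat metric. The same conclusions then hold by (DM2), and there are no boundary points.

\begin{cor}\label{aspherical}
For every total weight $a$, the universal orbifold cover of $\cX$ is a contractible complex manifold, on which $G$ acts properly. If $a\geq1$, then $\tau$ has infinite order in $G$.
\end{cor}

\begin{proof}
For $a<1$ this is (DM1). For $a\geq1$, the pull-back of $\cX\to M$ to $Y$ is a principal $\CC^\times$-bundle over a contractible manifold. Its fundamental group is infinite cyclic and is generated by $\tau$.
\end{proof}

\section{Finding the basis}

In this section we prove Theorem \ref{main}. We treat two situations together.
\begin{itemize}
\item In the \emph{finite case}, $G$ is a finite complex reflection group acting on a Hermitian space $Y$ with no nonzero fixed vector. Then $B$ is its braid group, $H$ is its generic Hecke algebra \cite{BMR}, and we put $\bar B=B$, $\bar G=G$.
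\item In the \emph{infinite case}, $a\geq1$ and $Y$ is as above. We put $\bar B=B/\langle\tau\rangle$ and $\bar G=G/\langle\tau\rangle$.
\end{itemize}
Let $T$ be the universal cover of the complement of the mirrors in $Y$, and let $\bar T$ be its metric completion. The group $\bar B$ acts on $\bar T$ by isometries. The mirrors are fixed by reflections, so they are totally geodesic.

Let $\tilde x,\tilde y\in T$ lie above $x,y\in Y$. We call the pair \emph{generic} if $y$ has trivial stabiliser and all the geodesics $[x,gy]$, $g\in\bar G$, avoid the mirrors. For a given $x$ this holds for almost every $y$, because the mirrors have real codimension $2$. The lift of $[x,gy]$ starting at $\tilde x$ then ends at $b_g\tilde y$, for a unique $b_g\in\bar B$ above $g$. We denote by $U=U(\tilde x,\tilde y)\subset H$ the $R$-span of all the preimages in $B$ of the elements $b_g$. We will prove that $H=U$.

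\subsection{Shortest paths}

\begin{lem}\label{wellorder}
For all $p,q\in\bar T$, the set $\{d(p,bq):b\in\bar B\}$ is well ordered, and $p$ and $q$ are joined by a shortest path.
\end{lem}

\begin{proof}
The orbits of $\bar B$ in $\bar T$ are discrete, and closed balls in the quotient are compact. For $a>1$ this follows from Corollary \ref{completion}(ii). In the other cases it is clear. So each point $o\in\bar T$ has a ball in which distances to $o$ equal the corresponding distances in the quotient.

Suppose that $d(p,b_iq)$ decreases strictly to $\ell$. Take paths $c_i$ from $p$ to $b_iq$, of constant speeds tending to $\ell$. We may assume that their images in the quotient converge uniformly to a path $\bar c$, of length at most $\ell$. Choose a subdivision $0=s_0<\dots<s_m=1$ and times $t_j\in[s_{j-1},s_j]$, such that $(\ell+1)(s_j-s_{j-1})$ is less than half the radius of the ball attached to $\bar c(t_j)$. For $i$ large, lift $\bar c(s_j)$ and $\bar c(t_j)$ to points close to $c_i(s_j)$ and $c_i(t_j)$. We get a chain from $p$ to $b_iq$ whose consecutive distances equal those in the quotient. Hence $d(p,b_iq)\leq\ell$, a contradiction.

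Now take a sequence of approximate midpoints of $p$ and $q$. By compactness in the quotient, we may assume that they are points $o_i$ of one orbit. By the first part, we may also assume that $d(p,o_i)$ and $d(o_i,q)$ are nondecreasing. Their sum is at least $d(p,q)$ and tends to it, so the $o_i$ are midpoints. A complete metric space with midpoints has shortest paths.
\end{proof}

\begin{lem}\label{refraction}
If $a>1$, a shortest path in $\bar T$ between two points of $T$ lies over $M$.
\end{lem}

\begin{proof}
Parametrise the path by arc length, and suppose that $0$ is the first time at which it lies over a boundary point. By Corollary \ref{completion}, we may write it near this time as $(b,\nu)$, where $\nu$ lies in the completed universal cover of a horn minus its mirrors. In this space $r=0$ is a single point, and $r$ is the distance to it. Radial projection from level $r$ to a lower level $r'$ multiplies lengths by at most $(r'/r)^2$.

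Let $\nu'$ have the same ends as $\nu$ on an interval $I$, and suppose that $r\leq\eps$ on both. By Proposition \ref{product},
\begin{equation}\label{eq:min}
\int_I|\dot\nu|^2\leq(1+C\eps^2)\int_I|\dot\nu'|^2+C\eps^2|I| .
\end{equation}

Let $t_\eps<0$ be the last time before $0$ at which $r=\eps$. Then $t_\eps\to0$ as $\eps\to0$. Comparison with a radial segment shows that $\nu$ has length $\eps+o(\eps)$ on $[t_\eps,0]$. So it has length $\eps+o(\eps)$ on $[t_{2\eps},t_\eps]$, and the projection of this portion to level $\eps$ has length $o(\eps)$. Summing over dyadic scales, we see that $\nu(t_\eps)$ can be joined to a fixed radial segment by a path of length $o(\eps)$ within level $\eps$.

Suppose that $r=0$ on some interval $[0,h]$ with $h>0$. We compare with a radial segment of constant speed on $[t_\eps,h]$. Then \eqref{eq:min} gives $\eps^2/|t_\eps|=O(\eps^2)$, which is impossible.

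Otherwise, the first time $t'_\eps>0$ at which $r=\eps$ tends to $0$, and the previous argument applies to $\nu(t'_\eps)$ too. Two fixed radial segments are at distance $O(\eps^2)$ within level $\eps$. Hence $\nu(t_\eps)$ and $\nu(t'_\eps)$ are joined within this level by a path of length $o(\eps)$. With $h=t'_\eps-t_\eps$, the inequality \eqref{eq:min} gives $4\eps^2/h\leq o(\eps^2)/h+C\eps^2h$. This is again impossible.
\end{proof}

\subsection{Straightening at the mirrors}

Fix a generic pair $\tilde x,\tilde y$. Call $b\in\bar B$ \emph{bad} if its preimages in $B$ are not in $U$. This does not depend on the preimage, since $\tau U=U$ in the infinite case. If there are bad elements, then by Lemma \ref{wellorder} one of them minimises $d(\tilde x,b\tilde y)$. We call it \emph{minimal}.

For $p\in Y$, let $W_p$ be the finite reflection group generated by the reflections in the mirrors through $p$. We say that a finite reflection group is \emph{spanned by segments} if $H=U$ for all its generic pairs. Adding a trivial summand to the representation does not affect this property.

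\begin{lem}\label{straight}
Let $c$ be a shortest path from $\tilde x$ to $b\tilde y$. Suppose that $c$ projects to a path in $Y$, and that $W_p$ is spanned by segments for every point $p$ of this path. Then $b$ is not a minimal bad element.
\end{lem}

\begin{proof}
Suppose that it is. If $c$ meets no mirror, its projection is a geodesic, and $b$ is one of the $b_g$. So let $t$ be the first time at which the projection meets a mirror, at a point $p$. Up to time $t$ it is a geodesic $\gamma$ issued from $x$. Its unit velocity $e$ at $p$ is tangent to no mirror, because the mirrors are totally geodesic. The distance from $c(t)$ to a nearby point of $\bar T$ equals the distance between their projections. So the projection leaves $p$ along a geodesic, with some unit velocity $e'$.

Use normal coordinates at $p$. In them $W_p$ acts linearly, and the metric is as close to Euclidean as we wish. The braid group $B_p$ of $W_p$ maps to $B$ and fixes $c(t)$, and the Hecke algebra of $W_p$ maps to $H$. Apply the hypothesis to the point $c(t-\eps)$ and to a generic point of $T$ very close to $c(t+\eps)$. We obtain elements $\beta_w\in B_p$ above $w\in W_p$ such that $1\in\sum_wR\beta_w$ in $H$, and
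\[
d\big(c(t-\eps),\beta_w\,c(t+\eps)\big)\leq\eps\,|e+we'|+o(\eps).
\]
As $b\in\sum_wR\beta_wb$, one of the elements $\beta_wb$ is bad.

The path made of $c$ up to time $t$ and of $\beta_wc$ afterwards joins $\tilde x$ to $\beta_wb\tilde y$, and it has the same length as $c$. If $we'\neq e$, the inequality above shortens it, which contradicts minimality. So $we'=e$. We have found another minimal bad element, with a shortest path whose projection follows $\gamma$ beyond $p$. This path has the same image in $Y/\bar G$ as $c$.

Repeat the argument at the next mirror. Since the image in $Y/\bar G$ is a fixed compact path and $\gamma$ meets the mirrors at isolated times, the process stops after finitely many steps. At the end, $\gamma$ is a geodesic from $x$ to a point of $\bar Gy$ that meets a mirror. This contradicts genericity.
\end{proof}

\subsection{The finite case}

The freeness of $H$ is known in this case. We need the following more precise statement as the local input for the infinite case.

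\begin{prop}\label{finite}
Every finite complex reflection group is spanned by segments.
\end{prop}

\begin{proof}
For a cyclic group of order $e$ in rank $1$, the $b_g$ are $e$ consecutive powers of the generator, and they span $H$. We proceed by induction on the rank, which we assume to be at least $2$.

If $p\neq0$, then $W_p$ has smaller rank. By Lemma \ref{straight}, a shortest path of a minimal bad element passes through the origin. Consequently
\begin{equation}\label{eq:short}
d(\tilde x,b\tilde y)<|x|+|y|\quad\Longrightarrow\quad b\in U(\tilde x,\tilde y).
\end{equation}

Remove from $T$ the points above the rays $\RR_{<0}\,gx$, $g\in G$. They have real codimension at least $3$, so the remaining set $T'$ is connected. For $\tilde y$ in a compact subset of $T'$, the numbers $|x|+|y|-|x-gy|$ have a positive lower bound. Hence, if $\tilde y$ and $\tilde y'$ are generic and sufficiently close in this compact set, each $b_g$ defined by $\tilde y$ satisfies $d(\tilde x,b_g\tilde y')<|x|+|y'|$. By \eqref{eq:short} and symmetry, $U(\tilde x,\tilde y)=U(\tilde x,\tilde y')$.

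It follows that $U$ does not depend on the generic point $\tilde y$. But $U(\tilde x,b\tilde y)=U(\tilde x,\tilde y)\,b^{-1}$ for all $b\in B$. So $U$ is a right ideal containing a unit, and $U=H$.
\end{proof}

\subsection{The infinite case}

\begin{thm}\label{span}
If $a\geq1$, then $H=U$ for every generic pair.
\end{thm}

\begin{proof}
Otherwise there is a minimal bad element, and by Lemma \ref{wellorder} it has a shortest path. This path lies over $M$, by Lemma \ref{refraction} if $a>1$, and because $M$ is compact if $a=1$. So it projects to $Y$. This contradicts Lemma \ref{straight} and Proposition \ref{finite}.
\end{proof}

\begin{prop}\label{indep}
Braids with distinct images in $G$ are $R$-linearly independent in $H$.
\end{prop}

\begin{proof}
We use Etingof's theorem \cite[Theorem 3.7]{Eti}. Let a discrete group $G$ act properly, faithfully and holomorphically on a simply connected complex manifold $E$ with $\pi_2(E)\otimes\mathbb Q=0$. Let $E'$ be the set of points with trivial stabiliser. Consider the quotient of $\CC[\pi_1(E'/G)][[\mathbf t]]$ by the relations
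\[
\prod_{m=1}^e\big(s-\exp(2\pi im/e+t_m)\big)=0,
\]
one for the meridian $s$ of each orbit of reflection hypersurfaces of order $e$, with separate variables for each orbit. The theorem says that this algebra is a flat formal deformation of $\CC G$.

By Corollary \ref{aspherical}, it applies to the universal cover $E$ of $\cX$, for which $E'/G=V^\circ/\Sigma$. By flatness, braids with distinct images in $G$ are linearly independent over $\CC[[\mathbf t]]$ in the formal algebra. The substitution $u_{ij,m}\mapsto\exp(2\pi im/e_{ij}+t_{ij,m})$ embeds $R$ in $\CC[[\mathbf t]]$ and maps $H$ to this algebra. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $a<1$, the elements $b_g$ span $H$, by (DM1) and Proposition \ref{finite}. If $a\geq1$, choose a preimage $\tilde b_g\in B$ of each $b_g$. By Theorem \ref{span},
\[
H=\sum_{g\in\bar G}\ \sum_{j\in\ZZ}R\,\tau^j\tilde b_g .
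\]
Since $\tau$ has infinite order in $G$, exactly one of the braids $\tau^j\tilde b_g$ lies above each element of $G$. In both cases the spanning set is a basis, by Proposition \ref{indep}.
\end{proof}

\section{An application: the tower of Hecke algebras}

Markov traces are defined on the sequence of algebras $H_n(k)$, $n\geq2$. We show that each of these algebras is a subalgebra of the next. For even $k$, injectivity for the groups also follows by forgetting a strand in the pure braid group. For odd $k$ there is no such map, since $G_n(k)$ does not permute the strands.

\begin{thm}
For all $m\geq2$ and $k\geq3$, the maps $G_m(k)\to G_{m+1}(k)$ and $H_m(k)\to H_{m+1}(k)$ are injective.
\end{thm}

\begin{proof}
By Theorem \ref{main} and Proposition \ref{indep}, the second assertion follows from the first. Take $n=m+1$ points of weight $1/2-1/k$, and let $S$ consist of $m$ of them. If $a_S<1$, then $G_m(k)$ is a local group of $\cX$, and it embeds by Corollary \ref{aspherical}.

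Suppose that $a_S\geq1$. Let $O\subset M$ be the region where $L_S$ exceeds a large constant. Placing $c_S$ at $0$ and the last point at $1$, we identify $O$ with the set of configurations of small diameter in $\cX_S$. Its orbifold fundamental group is $G_m(k)$. Let $\tilde O$ be a component of its preimage in $Y$. It is enough to prove that $\tilde O$ is simply connected.

The completion of $Y$ is $\mathrm{CAT}(0)$. Let $Z$ be the set of limits in it of sequences in $\tilde O$ with $r\to0$. It is closed. It is connected, because shrinking the cluster defines a continuous map $\tilde O\to Z$ with dense image.

We claim that $Z$ is locally convex. Take two points of $\tilde O$ with $r\leq\delta$, at a small distance $h$ from each other. The geodesic between them lies in one product chart. Let $\eps$ be the maximum of $r$ on it. We may replace its normal part by a path of length at most $3\delta$ that descends radially, moves at a very low level and climbs back. With both paths parametrised by $[0,1]$, Proposition \ref{product} gives, if $\eps\geq\delta$,
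\[
4(\eps-\delta)^2\leq18\delta^2+C\eps^2h^2 .
\]
For $h$ below a fixed constant this forces $\eps\leq10\delta$. Letting $\delta\to0$ proves the claim.

By \cite[Proposition II.4.14]{BH}, the set $Z$ is convex. So the points of $Y$ within a small distance of $Z$ form a convex subset of $\tilde O$. Every loop in $\tilde O$ can be pushed into this subset by shrinking the cluster. Hence $\tilde O$ is simply connected.
\end{proof}

\end{document}
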